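# Noisy Reports and the Coase Conjecture with a Continuum of Values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a seller of a durable good who offers a new mechanism in every period and cannot commit to future ones. The buyer's value has a density bounded away from zero on an interval above the seller's cost. With posted prices, revenue converges to the lowest value as offers become frequent, and Doval and Skreta showed that general mechanisms do not change this conclusion when there are two values. We show that with a continuum of values the answer depends on the ratio of the highest value to the lowest. If the ratio is below two, the Coase conjecture holds in every equilibrium, whatever mechanisms are available in addition to prices. For every ratio above two it can fail when the seller may use any finite mechanism with deterministic delivery. In particular, it fails for the uniform distribution when the ratio is large.

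## 1 Introduction

Sellers of durable goods need not rely on prices alone. They can question their customers, reward the answers, and adopt privacy policies that limit what they learn. Yet the best known prediction about a monopolist without commitment was derived for posted prices. If every buyer values the good above cost (the *gap case*) and values have a density bounded away from zero, then revenue converges to the lowest value in all equilibria as offers become frequent (Coase, 1972; Fudenberg, Levine and Tirole, 1985; Gul, Sonnenschein and Wilson, 1986).

In this paper, we ask whether this prediction reflects the lack of commitment or the restriction to prices. Doval and Skreta (2022) provide the framework: in each period the buyer reports privately to a mechanism, and the seller sees only its output. They prove the Coase conjecture in this framework for two values (Doval and Skreta, 2024). Their analysis leaves open the classical case of a continuum of values.

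Our answer has a sharp threshold. Normalize the cost to $0$ and the lowest value to $1$, and let $\bar\theta$ be the highest value and $\delta$ the discount factor.

- If $\bar\theta<2$, revenue is $1+O((1-\delta)^{2-\bar\theta})$ in every equilibrium, for every class of mechanisms that contains posted prices.
- If $\bar\theta>2$ and the seller may use any finite mechanism with deterministic delivery, there is a prior with monotone hazard rate under which equilibrium revenue can stay bounded away from $1$. For large $\bar\theta$ the uniform prior has this property.

In the equilibria behind the second result, the seller departs from posted prices at most three times. On each occasion she sells nothing: the buyer chooses from a priced menu of experiments about his value, and both parties observe the result. No contract or private record outlasts a period.

Our approach resembles that of Li (2022), who studies a data broker whose customer can go on learning, at a cost, after the sale. Li's idea is that the customer's next step can be folded into the mechanism and its cost collected as a payment. A menu of experiments is then priced through the slopes of the customer's re-optimized value. Here the costly next step is waiting for later offers. Folding it into a price bounds revenue from below after every history, which yields the first result. Folding it into a menu of experiments lets the seller charge most buyers for avoiding a delay that she imposes on very few, which yields the second.

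The results have limits. We do not settle the boundary $\bar\theta=2$. We do not prove the failure when the seller can also randomize delivery, because our punishments do not cover such deviations. The revenue gain we obtain is a very small constant, which we have not tried to optimize.

### 1.1 Related Work

Work on richer mechanisms for durable goods can be divided according to whether information survives outside the public history. When it does not, Skreta (2006) shows that prices are optimal over a finite horizon if the seller observes the buyer's message. Bester and Strausz (2007) introduce noisy communication. Doval and Skreta (2022) show that general mechanisms can beat prices over two periods, and Doval and Skreta (2024), the paper closest to ours, treat the infinite horizon with two values. Strulovici (2017) proves a Coasian result for contract renegotiation with two types. When a contract or mediator can store reports privately, the conjecture fails (Brzustowski, Georgiadis-Harris and Szentes, 2023; Lomys and Yamashita, 2022). Our failure requires no such storage. It also keeps the classical demand side, unlike models with outside options or several goods (Board and Pycia, 2014; Nava and Schiraldi, 2019; Whitmeyer, 2026).

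Several of our tools are classical. Sustaining slowly falling prices by reverting to a stationary equilibrium is due to Ausubel and Deneckere (1989), who consider the no-gap case. Lemma 1 adapts the argument that prices never fall below the lowest value, and Lemma 4(a) is a form of the acceleration argument of Gul, Sonnenschein and Wilson (1986). We segment the prior as in Bergemann, Brooks and Morris (2015), subject to the ratchet constraints of Laffont and Tirole (1988). We attach payments to signals by inverting a matrix, as in Crémer and McLean (1988).

## 2 Model

A seller owns one unit of a good that is worthless to her. The buyer has a private value $\theta\in\Theta=[1,\bar\theta]$ with distribution $F$. Both have quasi-linear utility and discount factor $\delta\in(0,1)$, and we write $\Delta=1-\delta$. Each period proceeds as follows.

1. The seller offers a mechanism from a class $\mathcal M$. A mechanism maps each message to a distribution over a delivery decision, a payment and a signal.
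2. The buyer either declines publicly, in which case nothing happens, or sends a message privately.
3. The delivery decision, payment and signal are drawn and publicly observed. The game ends if the good is delivered.

Payments may have either sign. To keep payoffs well defined, they lie in a bounded interval, which may depend on $\delta$ and is large enough to contain the payments used below. The class $\mathcal M$ always contains the posted prices.

**Definition 1.** The class $\mathcal M_{\det}$ consists of all mechanisms with finitely many messages and outcomes in which each message leads to delivery with probability zero or one.

An *equilibrium* is a perfect Bayesian equilibrium in which the buyer conditions on his value and the public history. Every type in $\Theta$ best responds after every history. The seller's own offers do not change her belief. After any offer she updates by Bayes' rule, and her belief after a probability-zero outcome is unrestricted. Thus each continuation is an equilibrium of the game that starts from the current belief.

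Given an equilibrium, let $U(\theta)\ge 0$ be the buyer's payoff. If $\tau\in\{0,1,\dots,\infty\}$ is the delivery date, his *delay* is $D(\theta)=1-\mathbf E[\delta^\tau\mid\theta]$. The function $U$ is a maximum of affine functions and has subgradient $1-D$, so $D$ is nonincreasing. With $L(\theta)=\int_1^\theta D$, we have $U(\theta)=U(1)+\theta-1-L(\theta)$. The expected discounted payment is therefore

$$T(\theta)=1-U(1)+L(\theta)-\theta D(\theta),\tag{1}$$

which is nondecreasing in $\theta$. Revenue is $\mathrm{Rev}=\mathbf E[T(\theta)]$.

**Definition 2.** The *Coase conjecture* holds for $(F,\mathcal M)$ if $\mathrm{Rev}\to1$ and $\mathbf E[\theta D(\theta)]\to0$ as $\delta\to1$, uniformly over equilibria.

## 3 Narrow Supports

A buyer who turns down a price must bear the cost of waiting. The seller can collect that cost today, and repeating this observation gives the following guarantee.

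**Lemma 1.** *At every belief and in every equilibrium, $\mathrm{Rev}\ge1$. Hence $\mathbf E[\theta D(\theta)]\le \mathbf E[L(\theta)]$.*

This single constraint, imposed after every history, bounds the total delay.

**Theorem 1.** *Fix any class $\mathcal M$, any equilibrium, and any $w\ge0$ with $F(1+w)>0$. Then $\mathrm{Rev}-1$ and $\mathbf E[\theta D(\theta)]$ both lie between $0$ and*

$$w+\bar\theta\,(\Delta+\bar\theta w)\left(\frac{\bar\theta}{F(1+w)}\right)^{\bar\theta-1}.$$

*In particular, if $F$ has a density bounded away from zero and $\bar\theta<2$, taking $w=\Delta$ gives the bound $O(\Delta^{2-\bar\theta})$, and the Coase conjecture holds.*

Intuitively, the seller tolerates delay for low types only while high types remain from whom to extract rent. Those high types must leave faster than the low types, so each extension of the delay uses up a multiple of their number. Beliefs need not be truncations of the prior and may move up or down. We therefore express this accounting as a convex inequality, which survives any splitting of beliefs. The proofs are in Appendix A.

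## 4 Wide Supports

We now show that the threshold in Theorem 1 is real.

**Theorem 2.** *There are numbers $K_h\ge1$, defined for $h>2$ and bounded by a fixed power of $h$, with the following property. Let $2<h<\bar\theta\le2h$. Let $F$ have a constant density $f>0$ on $[1,h)$ and a constant positive density on $[h,\bar\theta]$. Suppose that for some $\eta\in(0,1)$ and $a\in(1+\eta,h-1)$,*

$$f\cdot\frac{(K_h/\eta)^{1/a}}{1-2^{-(1-(1+\eta)/a)}}\le\frac{1-F(h)}{100}.\tag{2}$$

*Then there is $c>0$ such that, for all $\delta$ close to one, the game with class $\mathcal M_{\det}$ has an equilibrium with $\mathrm{Rev}\ge1+c$.*

The proof has three parts.

First, the buyer can answer any unexpected mechanism by pooling. The stationary equilibrium of the posted-price game therefore remains available as a punishment (Appendix B).

Second, we find beliefs at which the seller can do much better than this punishment (Appendix C). Suppose that a few buyers have values near $1$, many have values near $1+z$, and many have values near $h$. An experiment mixes some of the lowest buyers with a crowd of high buyers, which makes them wait. The middle buyers pay to avoid this experiment. The difficulty is to keep the high buyers from imitating the middle ones. We do so with an additional signal that excludes the lowest buyers and leads to an immediate sale.

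Third, the seller will wait in order to protect this gain, and the presence of further high buyers makes her willing to wait longer (Appendix D). Buyers at distance about $z$ from the lowest value have mass of order $z$ and generate a gain of almost order $z$. Stretching that gain into a constant delay takes about $z^{-1/(\bar\theta-1)}$ high buyers for each of them. The total requirement is roughly the sum of $z^{1-1/(\bar\theta-1)}$ over dyadic $z$, which converges exactly when $\bar\theta>2$.

## 5 Applications

**Uniform values.** Let $F$ be uniform on $[1,\bar\theta]$, and take $h=\bar\theta/2$, $a=h/2$ and $\eta=1/4$. Then $f=1/(\bar\theta-1)$ and $1-F(h)\ge1/2$. As $\bar\theta\to\infty$, the fraction on the left of (2) tends to $2$, so (2) eventually holds.

**Corollary 1.** *For all sufficiently large $\bar\theta$, the Coase conjecture fails for the uniform prior on $[1,\bar\theta]$ and the class $\mathcal M_{\det}$.*

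**The threshold.** Given $\bar\theta>2$, choose $h\in(2,\bar\theta)$ with $h\ge\bar\theta/2$, and then any feasible $\eta$ and $a$. Condition (2) holds for small $f$. The density is then nondecreasing, so the hazard rate is monotone.

**Corollary 2.** *Let $\mathcal M=\mathcal M_{\det}$, and consider priors on $[1,\bar\theta]$ whose density is bounded away from zero and infinity. If $\bar\theta<2$, the Coase conjecture holds for all of them. If $\bar\theta>2$, it fails for one with a monotone hazard rate.*

## Appendix A: Narrow Supports

**Proof of Lemma 1.** Let $v\ge0$ be the infimum of revenue over all beliefs and equilibria. Suppose the seller posts $p<\Delta+\delta v$ and is refused with positive probability. Let $\mathbf E'$ and $U'$ refer to the posterior and continuation after refusal. Each refusing type has $\theta-p\le\delta U'(\theta)$. Total surplus is at most $\mathbf E'[\theta]$, so $\mathbf E'[U']\le\mathbf E'[\theta]-v$. Hence $p\ge\Delta\mathbf E'[\theta]+\delta v\ge\Delta+\delta v$, a contradiction.

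Every such price is therefore accepted. This gives $v\ge\Delta+\delta v$, so $v\ge1$. The second claim follows from (1) and $U(1)\ge0$. ∎

**Proof of Theorem 1.** Let $E=[1,1+w]$ and $\gamma=1-1/\bar\theta$. For any equilibrium at any belief $\mu$ with $\mu(E)>0$, define

$$y=\mathbf E_\mu[D\mid E],\qquad G=\frac{\mathbf E_\mu[\theta D]}{\mu(E)},\qquad \Psi=\frac{\mathbf E_\mu[\theta]}{\mu(E)}\ge1 .$$

Since $D\le y$ above $E$, we have $L(\theta)\le w+(\theta-1)y\le\theta(\gamma y+w)$. Lemma 1 gives

$$G\le(\gamma y+w)\Psi.\tag{3}$$

Let $I$ indicate that there is no delivery in the first period, and let primes refer to the next period. Then $D(\theta)=\mathbf E[I(\Delta+\delta D'(\theta))\mid\theta]$. Bayes' rule gives

$$y=\mathbf E[I(\Delta+\delta y')\mid E],\qquad G\ge\mathbf E[I(\Delta\Psi'+\delta G')\mid E],\tag{4}$$

where the inequality discards histories at which $E$ has probability zero.

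Put $y_0=\Delta+\bar\theta w$ and

$$\psi(y)=\begin{cases}y,&y\le y_0,\\ y_0\,(1-\gamma+\gamma y/y_0)^{1/\gamma},&y>y_0.\end{cases}$$

This function is convex, and its derivative $\dot\psi$ is continuous and strictly increasing above $y_0$. For $y\ge y_0$ we have $\psi(y)=(\gamma y+(1-\gamma)y_0)\dot\psi(y)$. Hence, if $y+\Delta>y_0$,

$$\psi(y)\ge\psi(y+\Delta)-\Delta\dot\psi(y+\Delta)=(\gamma y+w)\,\dot\psi(y+\Delta).$$

Let $\lambda$ be the largest number in $[0,1]$ such that $G\ge\lambda\psi(y)$ for all beliefs and equilibria under consideration. By the last display and (3), we always have

$$\Psi\ge\max\{1,\lambda\dot\psi(y+\Delta)\}.\tag{5}$$

We claim that $\lambda=1$. Suppose not, and let $\chi(y)=\Delta\max\{1,\lambda\dot\psi(y+\Delta)\}+\delta\lambda\psi(y)$. Convexity and $\psi(0)=0$ give $\psi(\Delta+\delta y)\le\delta\psi(y)+\Delta\dot\psi(\Delta+\delta y)$. Thus

$$\chi(y)-\lambda\psi(\Delta+\delta y)\ge\Delta\big[\max\{1,\lambda\dot\psi(y+\Delta)\}-\lambda\dot\psi(\Delta+\delta y)\big].$$

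The bracket is positive if $\lambda\dot\psi(\Delta+\delta y)<1$. Otherwise $\lambda>0$ and $\Delta+\delta y>y_0$, so $y>0$, and the bracket is positive by strict monotonicity of $\dot\psi$.

By compactness there is $\lambda_1>\lambda$ with $\chi(y)\ge\lambda_1\psi(\Delta+\delta y)$ on $[0,1]$. Now (4), (5) and Jensen's inequality give

$$G\ge\mathbf E[I\chi(y')\mid E]\ge\lambda_1\mathbf E\big[\psi\big(I(\Delta+\delta y')\big)\mid E\big]\ge\lambda_1\psi(y).$$

This contradicts the choice of $\lambda$.

Since $(1-\gamma)/\gamma=1/(\bar\theta-1)$, inequality (5) with $\lambda=1$ implies $\gamma y\le y_0\Psi^{\bar\theta-1}$. By (1) and Lemma 1, both quantities in the theorem lie between $0$ and $\mathbf E[L]\le w+\bar\theta\gamma y$. Finally, $\Psi\le\bar\theta/F(1+w)$ at the prior. ∎

## Appendix B: Punishments and Menus of Experiments

From now on $\mathcal M=\mathcal M_{\det}$. We write beliefs as finite measures $\nu$ of mass $|\nu|$, and scale revenue by $|\nu|$. All beliefs on the paths we construct are atomless, and we use the right-continuous version of $D$.

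Let $\varphi(x)$, for $0\le x\le|\nu|$, be the right-continuous quantile function of $\nu$, with $\varphi(|\nu|)$ the top of the support. We use the following result.

**Stationary equilibrium** (Gul, Sonnenschein and Wilson, 1986; Ausubel and Deneckere, 1989, Theorem 4.2). *The posted-price game has an equilibrium described by a bounded nondecreasing function $P$ and functions $V,t$ such that*

$$V(x)=\max_{0\le y\le x}\{(x-y)P(y)+\delta V(y)\},\qquad P(x)=\Delta\varphi(x)+\delta P(t(x)),$$

*where $t(x)$ attains the maximum. On its path, when the lowest $x$ units of mass remain, the seller posts $P(t(x))$ and the lowest $t(x)$ units refuse. Her revenue is $V(|\nu|)$.*

We let types outside the support best respond to the seller's strategy. At the point mass on $\bar\theta$, the seller always posts $\bar\theta$ and every type gets zero. We use this continuation whenever the buyer declines a prescribed offer that should have been taken with probability one.

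**Lemma 2.** *The stationary equilibrium extends to $\mathcal M_{\det}$. Moreover, take any opening mechanism, followed by equilibria at the resulting posteriors, and suppose the buyer's response is optimal given these continuations. If revenue is at least $V(|\nu|)$, this outcome is an equilibrium outcome.*

*Proof.* Given a mechanism, let $p$ be the least expected payment among delivering messages, with $p=\infty$ if there are none. Let $g\ge0$ be the largest expected receipt from a non-delivering message or from declining. Both players treat the mechanism as the price $p+g$. Types who would accept that price send a cheapest delivering message. All other types take one common action that yields $g$. Every outcome without delivery is treated as a refusal of $p+g$.

These beliefs satisfy Bayes' rule, and the buyer behaves optimally. The seller earns what the price $p+g$ would earn, less $g$, so she has no profitable deviation. For the second claim, answer every other opening offer as in this equilibrium. ∎

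In particular, the seller may *wait* before starting an equilibrium, by posting a price above $\bar\theta$, as long as her discounted revenue is at least $V(|\nu|)$. Each such period replaces $D$ by $\Delta+\delta D$.

The next lemma prices a menu of experiments. It is the counterpart of the integral incentive condition in Li (2022, Lemma 1).

Let $\nu=\sum_s\nu_s$ be carried by finitely many disjoint intervals, called *classes*, the lowest of which contains $1$. Suppose $\nu_s=\pi^i_s\nu$ on class $i$. Attach to each $\nu_s$ an equilibrium with $U_s(1)=0$ and delay $D_s$. Given fees $e_i$, with fee zero for the lowest class, put

$$D^i=\sum_s\pi^i_sD_s,\qquad W_i(\theta)=\int_1^\theta(1-D^i)-e_i .$$

**Lemma 3.** *Suppose $(\pi_s^i)$ is an invertible square matrix and $W_i\ge W_j$ on class $i$, for all $i,j$. Then there is an opening mechanism with an optimal response that produces the posteriors $\nu_s$. It gives $U(1)=0$, and $D=\Delta+\delta D^i$ on class $i$.*

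*Proof.* Message $i$ yields no delivery and produces signal $s$ with probability $\pi^i_s$. By invertibility, there is a payment depending only on $s$ whose expectation under message $i$ is $\delta e_i$. This payment reveals nothing beyond $s$. A type who sends $i$ and then re-optimizes gets $\delta W_i(\theta)$. The lowest message gives at least zero, and declining gives zero. So reporting one's class is optimal, and $U=\delta\max_iW_i$. ∎

Suppose now that $\varphi(0)=1$. Along the stationary path, let $x_0=|\nu|$, and for $k\ge1$ let $x_k=t(x_{k-1})$, $p_k=P(x_k)$ and $c_k=\varphi(x_k)$. We call the $c_k$ *cutoffs*.

**Lemma 4.**

*(a) $x_k\le(1-1/c_k)\,x_{k-1}$.*

*(b) $U(1)=0$, $D(\theta)=1-\delta^{\#\{k:\,c_k>\theta\}}$, and $p_1\le1+\Delta\sum_k(c_k-1)$.*

*(c) $P\circ t$ is nondecreasing, and $V(x)\le xP(t(x))$. For $y<x$,*
$$(x-y)\big(P(y)-P(t(x))\big)\le\Delta V(y).$$

*(d) If $|\nu|\le1$ and $\nu$ has a density bounded below by a fixed positive constant on $\Theta$, then $D=O(\Delta)$ and $p_1=1+O(\Delta)$.*

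*Proof.* (a) Since $P\ge P(0)=1$, we have $V(x)\ge x$. The seller could make tomorrow's offer today, which would earn $(x_{k-1}-x_k)p_{k+1}+V(x_k)$. Hence $(x_{k-1}-x_k)(p_k-p_{k+1})\ge\Delta V(x_k)\ge\Delta x_k$. Now use $p_k-p_{k+1}=\Delta(c_k-p_{k+1})\le\Delta(c_k-1)$.

(b) Prices satisfy $p_k=\Delta c_k+\delta p_{k+1}\ge1$. So type $\theta$ prefers offer $k$ to offer $k+1$ exactly when $\theta\ge c_k$. Iterating the recursion bounds $p_1$.

(c) Prices fall along the path, so $V(x)\le xP(t(x))$. Let $y<x$. If $t(x)\ge y$, the other two claims are immediate. Otherwise $t(x)$ is feasible at $y$, so
$$V(y)+(x-y)P(t(y))\le V(x)\le V(y)+(x-y)P(t(x)).$$
This gives monotonicity. Combining the upper bound with $V(x)\ge(x-y)P(y)+\delta V(y)$ gives the last claim.

(d) We have $c_k-1\le Cx_k$ for a constant $C$. By (a), $x_k$ falls geometrically, and $x_k\le Cx_kx_{k-1}$. So $x_k=0$ after a bounded number of periods. Apply (b). ∎

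## Appendix C: Beating the Stationary Equilibrium

Fix any $h\in(1,\bar\theta)$, and let $\varepsilon=(h-1)/(100h)$. Take $0<w\le z\le\varepsilon^2$ and $h<h'\le\bar\theta$. Let $B$, $M$ and $H$ be the uniform probability measures on $[1,1+w]$, $[1+z,1+2z]$ and $[h,h']$. Put

$$n_z(u)=2+\frac{\log(1+u)}{\log(1/(2z))}.$$

**Lemma 5.** *Consider the stationary equilibrium at $\nu=bB+mM+kH$ with $b>0$. Let $n_H$ count the cutoffs in $[h,h']$, and let $n_L$ count the other cutoffs above $1$. Then $n_H\le h'\log(|\nu|/(b+m))$ and $n_L\le n_z(m/b)$, and $n_L\le1$ if $m=0$. Moreover,*

$$D\le\Delta(n_L+n_H),\qquad p_1\le1+\Delta(2zn_L+h'n_H),\qquad \int D\,d\nu\le h'\Delta|\nu| .$$

*Proof.* By Lemma 4(a), each cutoff multiplies the remaining mass by at most $1-1/h'\le e^{-1/h'}$. A cutoff in the support of $M$ multiplies it by at most $2z$. If $x_{k-1}\le b$, then $x_k\le x_{k-1}\cdot wx_k/b\le wx_k$, so $x_k=0$. Thus at most one $x_k$ with $k\ge 1$ lies in $(0,b)$. This gives the counts. The rest follows from Lemma 4(b) and $\int D\,d\nu\le\Delta\sum_{k\ge1}x_k$. ∎

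**Lemma 6.** *There is $C_h\ge1$, with $C_h=O(h)$ for $h\ge2$, such that the following holds. For every integer $N\ge1$ with $C_hN\Delta\le1$, there is $\Phi\in[1,C_h^N]$ depending only on $h$ and $N$. For all $h'\le2h$, the stationary equilibrium at $B+\Phi H$ has $D\ge N\Delta$ on $[1,h)$ and $D\le C_hN\Delta$ on $\Theta$.*

*Proof.* Let $A=1+4h/(h-1)$, $n=\lceil32hN/(h-1)\rceil$ and $\Phi=A^n-1$. Choose $C_h$ at least as large as $n/N$, $A^{n/N}$ and $(1+2hn\log A)/N$ for all $N$. For $h\ge2$ we have $A\le9$ and $n\le65N$, so $C_h=O(h)$ is possible. Lemma 5 gives the upper bound on $D$.

For $1\le y\le A^{n-1}$, Lemma 4(c) and $V(y)\le2hy$ give $P(t(Ay))\ge P(y)-\Delta(h-1)/2$. Therefore $P(Ay)-1\ge\Delta(h-1)/2+\delta(P(y)-1)$. Since $n\Delta\le1$,

$$P(A^n)-1\ge(h-1)(1-\delta^n)/2\ge(h-1)n\Delta/4\ge8hN\Delta .$$

On the other hand, $P(A^n)-1\le2h\Delta+p_1-1\le2h\Delta(n_H+2)$. So $n_H\ge2N$, and $D\ge1-\delta^{2N}\ge N\Delta$ below $h$. ∎

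In what follows $\delta\to1$ with $h$ and $\bar\theta$ fixed, and all claims are for $\delta$ close to one. The pair $(z,N)$ may vary with $\delta$. We call it *admissible* if

$$z\le z_h:=\min\{\varepsilon^2,\tfrac12(4C_h)^{-4/\varepsilon}\},\quad 2C_hN\Delta\le1,\quad zN\to\infty,\quad \frac{N\log(1/z)}{\log(1/\Delta)}\to\infty .$$

For $h\ge2$, the number $1/z_h$ is bounded by a fixed power of $h$. Our estimates do not depend on $w$ or $h'$. They are uniform over any family of pairs for which the two limits are uniform.

Put $\sigma=zN\Delta/4$, so that $\Delta=o(\sigma)$. Since $\Phi N^2\le(4C_h)^N$, admissibility gives

$$n_z(u)\le\varepsilon N/4+o(N)\quad\text{for all } u\le2\Phi N^2/(\Delta z).\tag{6}$$

**Definition 3.** A *seed* for $(z,N)$ is a triple $(b,m,r)$ with $0<b\le m$, $0<r\le4/(h-1)$ and $n_z(m/b)\le\varepsilon N/2$, such that the following holds. For all $w\le z$ and $h'\le2h$, the belief $\nu=bB+m(M+rH)$ has an equilibrium with

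$$U(1)=0,\quad D\le2C_hN\Delta,\quad L(h)\ge\sigma,\quad \mathrm{Rev}\ge(1+\sigma)|\nu|,\quad \int D\,d\nu=o(\sigma)|\nu| .$$

Multiplying $b$ and $m$ by a common factor preserves a seed. The conditions on the masses alone, with Lemmas 4(c) and 5, bound the punishment. For any $h'\le\bar\theta$, the stationary revenue at a belief $bB+mM+kH$ of mass $X\ge|\nu|$ is at most

$$X\big(1+\sigma/10+\bar\theta^2\Delta\log(X/|\nu|)\big).\tag{7}$$

**Lemma 7.** *Let $(z,N)$ be admissible, and attach the stationary equilibrium to $\nu_0=B+\Phi H$. For $s=1,2$, let $\nu_s=b_sB+m_s(M+r_sH)$, where $b_s\le1$ and $\frac1{h-1}\le r_1<r_2\le\frac3{h-1}$. Put*

$$m=m_1+m_2,\qquad S=m_1r_1+m_2r_2,\qquad \alpha=\frac{m_2r_2}{S}-\frac{m_2}{m}=\frac{m_1m_2(r_2-r_1)}{mS}.$$

*Suppose that $\alpha m/(\Phi N)\to\infty$ and $m\le2\Phi N^2/(\Delta z)$. Suppose also that, for all $w\le z$ and $h'\le2h$, the beliefs $\nu_1,\nu_2$ have equilibria with $U_s(1)=0$ such that:*

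*(i) $\int_\theta^{\theta'}(D_1-D_2)\ge\Delta(h-1)/2$ for all $\theta\in[1+z,1+2z]$ and $\theta'\in[h,h']$;*

*(ii) $D_1\le\varepsilon N\Delta/2$, and either $D_2\le\varepsilon N\Delta/2$ or both $b_2=0$ and $m_2r_2\le2\Delta S$;*

*(iii) $\int D_s\,d\nu_s=o(\sigma)|\nu_s|$ for $s=1,2$.*

*Then the masses of $\nu=\nu_0+\nu_1+\nu_2$ form a seed.*

*Proof.* We have $b=1+b_1+b_2\in[1,3]$ and $r=(S+\Phi)/m\in[r_1,r_2+o(1)]$. With (6), this gives the conditions on the masses.

We apply Lemma 3 to the classes $B,M,H$. The rows of $(\pi^i_s)$ are proportional to $(1,b_1,b_2)$, $(0,m_1,m_2)$ and $(\Phi,m_1r_1,m_2r_2)$. Their determinant is $\alpha mS+\Phi(b_1m_2-b_2m_1)\ge m(\alpha S-\Phi)>0$.

Let $\rho=\pi^H_0=o(\alpha/N)$. By (ii) and Lemma 6,

$$D^M,D^H\le\varepsilon N\Delta\ \text{ and }\ D^B\le C_hN\Delta\ \text{ on }\Theta,\qquad D^B\ge N\Delta/3\ \text{ on }[1,h).$$

Choose $e_M$ so that $W_M=W_B$ at $1+z$. The difference $W_M-W_B$ has slope at least $N\Delta/4$ below $h$, and at least $-\varepsilon N\Delta$ above $h$. So it is nonpositive on $[1,1+z]$. Since $(h-1-z)/4\ge\varepsilon h$, it is nonnegative on $[1+z,h']$.

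Next, let $\alpha'=\pi_2^H-\pi_2^M\ge\alpha-\rho\ge\alpha/2$. The slope of $W_H-W_M$ is

$$D^M-D^H=\alpha'(D_1-D_2)+\rho(D_1-D_0).$$

By (i), its integral from any point of class $M$ to any point of class $H$ is at least $\alpha\Delta(h-1)/4-2h\rho C_hN\Delta>0$. Hence some $e_H$ makes $W_H\le W_M$ on class $M$ and $W_H\ge W_M$ on class $H$. Finally, $W_H-W_B$ is increasing on $[1,1+z]$ and nonpositive at $1+z$. Every class therefore prefers its own message.

Lemma 3 now gives $U(1)=0$, $D\le D(1)\le2C_hN\Delta$ and $L(1+z)\ge zN\Delta/3=4\sigma/3$. By (iii) and Lemma 5,

$$\int D\,d\nu=\Delta|\nu|+\delta\sum_s\int D_s\,d\nu_s=o(\sigma)|\nu|.$$

Class $B$ has a vanishing share of the mass, so (1) gives $\mathrm{Rev}\ge(1+\sigma)|\nu|$. By (7) and Lemma 2, this is an equilibrium. ∎

**Lemma 8.**

*(a) Every admissible pair has a seed with $b\le\Delta m$ and $\frac1{h-1}\le r\le\frac{1.5}{h-1}$.*

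*(b) Let $\ell=\log(1/\Delta)$ and $\frac12\ell^{-1/2}\le z\le\ell^{-1/2}$. Some admissible pair $(z,N)$ with $N\Delta\to0$ has a seed with $m/b=\Delta^{-o(1)}$.*

*Proof.* (a) In Lemma 7, take

$$b_1=1,\quad b_2=0,\quad m_1=\frac{\Phi N^2}{\Delta z},\quad m_2=\Delta m_1,\quad r_1=\frac{1+z/2}{h-1-z},\quad r_2=\frac{1+z}{h-1-z}.$$

Then $r_2\le1.1/(h-1)$ and $\alpha\ge\Delta z/18$, so the conditions on $m$ hold.

We first show that $1+z$ is a static monopoly price for $M+r_2H$. This price earns $(1+z)(1+r_2)=hr_2$. A price $1+z+uz$ with $u\in[0,1]$ earns $(1+z+uz)(1+r_2-u)$, which is no larger because $z(1+r_2)\le1$. Higher prices earn at most $hr_2$ because $h'\le2h$.

No equilibrium earns more than the static monopoly revenue (Myerson, 1981). So by Lemma 2, an immediate sale at $1+z$ is an equilibrium outcome at $\nu_2$. It has $U_2(1)=0$, and $D_2=0$ from $1+z$ upward.

At $\nu_1$ we use the stationary equilibrium. We claim that $c_1\ge h$. Otherwise $x_1<y:=1+m_1$, and Lemma 5 and (6) give $p_1\le1+z/8$. Also $x_1\le2z|\nu_1|\le4zhm_1/(h-1)$, so $c_1\le1+z+4hz^2/(h-1)$. Monotonicity of $P\circ t$ gives $P(y)-p_1\ge\Delta(h-c_1)$ and $V(y)\le yp_1$. Lemma 4(c) with $x=|\nu_1|$ then yields

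$$1+\frac z2-\frac{6hz^2}{(h-1)^2}\le r_1(h-c_1)\le\Big(1+\frac1{m_1}\Big)p_1\le1+\frac z4 .$$

This contradicts $z\le\varepsilon^2$.

Hence $D_1\ge\Delta$ on $[1,h)$, which gives (i). Conditions (ii) and (iii) follow from Lemma 5 and (6). The resulting seed has $b=2\le\Delta m$ and $r\in[r_1,r_2+o(1)]$.

(b) Let $N_1=\lceil\ell/(\log\ell)^{1/2}\rceil$ and $N=\lceil\ell/(\log\ell)^{1/4}\rceil$. Both $(z,N_1)$ and $(z,N)$ are admissible. Let $\Phi$ correspond to $N$, and put $m=\Phi N^2=\Delta^{-o(1)}$. Note that $n_z(m)=O(N/\log\ell)=o(N_1)$.

For $\nu_1$, take the seed from (a) for $(z,N_1)$, scaled so that $m_1=m/2$. Then $b_1\le1$. Let the seller wait $k=\lfloor zN_1/8\rfloor$ periods before starting its equilibrium. This is allowed by (7), because $\delta^k(1+zN_1\Delta/4)\ge1+zN_1\Delta/16$. Thus

$$k\Delta/2\le D_1\le k\Delta+2C_hN_1\Delta\quad\text{on }\Theta,$$

and the average delay at $\nu_1$ is $O(zN_1\Delta)=o(\sigma)$.

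For $\nu_2$, take $b_2=1$, $m_2=m/2$ and $r_2=2r_1$, with the stationary equilibrium. Then $\alpha=1/6$. Lemma 5 gives $n_L=o(N_1)$ and $n_H=O(1)$, so (ii) and (iii) hold. By Lemma 4(b), the integral of $D_2$ in (i) is at most $\Delta(zn_L+2hn_H)=o(k\Delta)$. The integral of $D_1$ is at least $k\Delta(h-1)/4$, and $k\to\infty$, so (i) holds. ∎

## Appendix D: Wide Supports

We first stretch a seed into a long delay. The notation is that of Appendix C.

**Lemma 9.** *Fix $1<h<\bar h\le\bar\theta$ and $0<a<h-1$. There is $\xi>0$ with the following property. Take a seed of total mass $X_0$ with $\sigma\le\xi$, and an integer $n\le\xi/\Delta$. Define*

$$X_i=X_{i-1}\Big(1+\frac{\Delta}{\sigma/8+ai\Delta}\Big),\qquad\text{so that}\qquad X_n\le X_0\Big(1+\frac{8an\Delta}{\sigma}\Big)^{1/a}.$$

*Let $\bar\nu$ be $bB+mM$ plus a uniform measure on $[h,\bar h]$, with $|\bar\nu|\ge X_n$. Let $\nu^i$ be the lowest $X_i$ units of mass of $\bar\nu$, and suppose that $\nu^0$ is carried by $[1,2h]$. Then $\nu^n$ has an equilibrium with $U(1)=0$ and*

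$$D\ge1-\delta^n\ \text{ on }[1,h),\qquad D\le1-\delta^n+2C_hN\Delta\ \text{ on }\Theta .$$

*Proof.* The bound on $X_n$ follows by comparing $\sum_i\Delta/(\sigma/8+ai\Delta)$ with an integral. Choose $\xi\le1/4$ such that $(h-1)(1-\xi)-\xi\ge(1+3\xi)a$.

At $\nu^0$, play the equilibrium of the seed, with buyer payoff $U_0$. At $\nu^i$ for $i\ge1$, the seller posts the price $\hat p_i$ that leaves the highest type of $\nu^{i-1}$ indifferent. Higher types buy and lower types refuse, so the posterior is $\nu^{i-1}$. The buyer's payoff $U_i$ equals $\delta^iU_0$ on $[1,h]$. Since $D$ is nonincreasing, this gives both bounds on $D$.

It remains to check the seller's incentives. The function $\theta-U_i(\theta)$ is nondecreasing, and $U_0(h)\le h-1-\sigma$. Hence

$$\hat p_i\ge h-U_i(h)\ge1+\delta^i\sigma+(h-1)(1-\delta^i).$$

Let $q_i=1+\sigma/2+\xi i\Delta$. Using $\delta^i\ge1-\xi$ and $1-\delta^i\ge(1-\xi)i\Delta$, we get

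$$\hat p_i-q_i\ge(1+3\xi)(\sigma/8+ai\Delta),\qquad q_i-\delta q_{i-1}\le(1+3\xi)\Delta .$$

Let $R_i$ be the revenue at $\nu^i$. We have $R_0\ge X_0q_0$. If $R_{i-1}\ge X_{i-1}q_{i-1}$, then

$$R_i-X_iq_i\ge(X_i-X_{i-1})(\hat p_i-q_i)-X_{i-1}(q_i-\delta q_{i-1})\ge0 .$$

Since $\log(X_i/X_0)\le8i\Delta/\sigma$ and $\Delta=o(\sigma)$, the bound (7) at $\nu^i$ is at most $X_iq_i$. Lemma 2 completes the induction. ∎

**Proof of Theorem 2.** Let $K_h=2^{12}hC_h/z_h$, and choose $\beta$ with $1/a<\beta<1/(1+\eta)$. Put $z_j=2^{-j}z_h$ for $j=0,\dots,J$, where $z_J\in(\Delta^\beta/2,\Delta^\beta]$. Let $w=z_J$ and $h_1=1+2z_0$. We partition $\Theta$, from the bottom up, into the classes

$$B=[1,1+w),\qquad M_j=[1+z_j,1+2z_j)\ \ (j=J,\dots,0),\qquad I=[h_1,h),\qquad H=[h,\bar\theta].$$

Fix $d\in(0,1/100)$ so that $4d$ is below the numbers $\xi$ that Lemma 9 provides for $(h,a)$ and for $(h_1,z_0)$. Put

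$$d_j=d\,(3-2^{-\eta j}),\qquad g_j=\eta d\,2^{-\eta j}/2 .$$

Then $d_0=2d$ and $d_j+g_j\le d_{j+1}<3d$.

Each class other than $H$ will have its own signal, which it receives with probability $1/2$. We describe the measure and continuation equilibrium attached to each signal.

*Step 1: the signal of $M_j$.* Let $N_j=\lfloor g_j/(4C_h\Delta)\rfloor$. The product $z_jN_j$ is at least a constant times $\Delta^{\beta(1+\eta)-1}$, so the pairs $(z_j,N_j)$ are admissible, uniformly in $j$. Take the seed of Lemma 8(a), scaled so that its mass on $M_j$ is $fz_j/2$.

Apply Lemma 9 with $\bar h=\bar\theta$, $|\bar\nu|=X_n$, and the least $n$ such that $1-\delta^n\ge d_j$. The delay is at least $d_j$ on $[1,h)$ and at most $d_j+g_j/2+\Delta$ on $\Theta$. We have $X_0\le3fz_j$, $n\Delta\le4d$ and $\sigma\ge z_jg_j/(32C_h)$. So the total mass of this signal is at most

$$3fz_j\big(K_h2^{(1+\eta)j}/\eta\big)^{1/a}.\tag{8}$$

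Its mass on $B$ is at most $\Delta fz_j$.

*Step 2: the signal of $B$.* Choose $j^*$ with $\frac12\ell^{-1/2}\le z_{j^*}\le\ell^{-1/2}$. Take the seed of Lemma 8(b), scaled so that its mass on $B$ is $fw/2$. Apply Lemma 9 as in Step 1, with the least $n$ such that $1-\delta^n\ge3d$. The delay is at least $3d$ on $[1,h)$ and at most $3d+o(1)$ on $\Theta$.

The mass of this signal on $M_{j^*}$ is $\Delta^{\beta-o(1)}$. Since $\sigma\ge\Delta$, its total mass is at most $\Delta^{\beta-1/a-o(1)}=o(1)$.

*Step 3: the signal of $I$.* Here we use Appendix C with $h_1$ in place of $h$. Fix an index $j'$, independent of $\delta$, with $z_{j'}\le z_{h_1}$. Take the seed of Lemma 8(a) for $z=z_{j'}$ and $N=\lfloor d/(4C_{h_1}\Delta)\rfloor$. Its $\sigma$ is at most $z_0d$ and is bounded away from zero.

Apply Lemma 9 with parameters $(h_1,h,z_0)$ in place of $(h,\bar h,a)$, the least $n$ such that $1-\delta^n\ge d/2$, and $|\bar\nu|=X_n/\Delta$. The highest type of $\nu^n$ is $h_1+O(\Delta)$, so the condition on $\nu^0$ holds. Scale $\bar\nu$ to contain half the prior mass of $I$. Its mass outside $I$ is then $O(\Delta)$.

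At $\bar\nu$, the seller first waits $k$ periods, where $k$ is least with $1-\delta^k\ge z_0d/2$. She then posts the price that leaves the posterior $\nu^n$. This price is at least $1+(h_1-1)(1-\delta^{n+1})\ge1+z_0d$, and a share $1-\Delta$ of buyers accept it. In each of these periods, revenue per unit mass is thus at least

$$(1-z_0d/2-\Delta)(1-\Delta)(1+z_0d)\ge1+z_0d/3 .$$

By (7), stationary revenue per unit mass is at most $1+z_0d/10+o(1)$. So this is an equilibrium by Lemma 2. Its delay lies in $[z_0d/2,\,5d/4]$ on $\Theta$, and is at most $z_0d/2+2\Delta$ at $1+3z_0$.

*Step 4: the remaining signal.* Let $\rho$ be the probability that class $H$ receives a signal from Steps 1 and 2. Summing (8) and using (2) gives $\rho\le3z_0/100+o(1)\le z_0/20$. Class $B$ receives the signals of other classes with probability $O(\Delta^{1-\beta})$. Class $M_j$ does so with probability $o(g_j)$, and only if $j\in\{j^*,j'\}$. Class $I$ never does.

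All remaining mass receives one last signal, followed by the stationary equilibrium. This measure dominates a third of the prior, so its delay is $O(\Delta)=o(g_J)$ by Lemma 4(d).

*Step 5: the buyer's incentives.* The matrix $(\pi^i_s)$ is square. Suppose it annihilates a vector with entry $u_*$ for the last signal and entries $u_*+u_s$ for the others, and let $\|u\|=\max_s|u_s|$. The row of $H$ gives $|u_*|\le\rho\|u\|$. The other rows give $\|u\|/2\le|u_*|+o(1)\|u\|$. So the vector is zero, and the matrix is invertible.

Steps 1–4 give, on $[1,h)$,

$$D^B\ge3d/2,\qquad d_j/2\le D^{M_j}\le(d_j+g_j)/2 .$$

On all of $\Theta$ they give

$$D^B\le3d/2+o(1),\qquad z_0d/4\le D^I\le3d/4,\qquad D^H\le4\rho d+O(\Delta)\le z_0d/4 .$$

Hence $D^B\ge D^{M_J}\ge\dots\ge D^{M_0}\ge D^I\ge D^H$ on $[1,h)$. Choose the fees so that the functions $W_i$ of adjacent classes agree at their common endpoint. Then every type in $[1,h]$ prefers its own message.

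Above $h$, we have $W_H\ge W_I$ because $D^H\le D^I$. For any class $i$ below $I$, the difference $W_H-W_i$ is at least $(h-h_1)d/4\ge hd/10$ at $h$. It falls by at most $hz_0d/4$ over $[h,\bar\theta]$, so it stays positive. Lemma 3 therefore applies.

*Step 6: revenue.* In the resulting outcome, $d\le D\le2d$ on $[1,h_1)$ and $D(1+3z_0)\le z_0d/3$. By (1),

$$T(1+3z_0)\ge1+2z_0d-2z_0d/3\ge1+z_0d,\qquad T(1)\ge1-2d .$$

Payments are nondecreasing, the types below $1+3z_0$ have mass $3z_0f$, and (2) implies $f\le1/100$. Thus

$$\mathrm{Rev}-1\ge(1-3z_0f)z_0d-6z_0fd\ge z_0d/2 .$$

Stationary revenue at the prior is $1+O(\Delta)$ by Lemma 4(c) and (d). By Lemma 2, the outcome is an equilibrium outcome for all $\delta$ close to one. This proves the theorem with $c=z_0d/2$. ∎
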